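# Partitioning Hypergraphs Stays Hard: Superpolylogarithmic Inapproximability from P ≠ NP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of splitting an $n$-node hypergraph into $k$ parts of size at most $(1+\epsilon)\frac nk$ while cutting few hyperedges. For graphs, even exact bisection has an $O(\log n)$-approximation. We prove that no such result holds for hypergraphs unless P = NP: for every constant $C$, approximating the optimum within $2^{(\log\log n)^C}$ is NP-hard. This holds for every fixed $k\ge2$ and $0\le\epsilon<k-1$, already on hyperDAGs of maximum degree 2. The same bound holds for Minimum $p$-Union.

Earlier superconstant lower bounds for these problems needed stronger hypotheses. Our reduction is deterministic and does not use the PCP theorem. It rests on a form of proof composition that stays sound under a single global cardinality constraint.

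## 1 Introduction

Balanced hypergraph partitioning is a standard model for distributing a computation over $k$ processors. Nodes are operations, hyperedges are shared data, and a cut hyperedge means communication. Practitioners solve the problem with heuristics, and it is natural to ask whether an efficient algorithm could come with a useful guarantee.

The evidence against this has been conditional on strong hypotheses. Papp, Anegg and Yzelman [14] ruled out a factor $n^{1/\mathrm{poly}\log\log n}$ under the Exponential Time Hypothesis (ETH). Recent preprints refute ETH (see [12]), so it matters what can be proved from P ≠ NP alone. To our knowledge, that assumption was not known to exclude any ratio that grows with $n$. In particular, it did not separate hypergraphs from graphs.

The difficulty is that the balance constraint is a single global count. A PCP-based reduction wants one answer to every question. A solution that only has to reach a total may instead give many answers to a few questions. Proof composition makes this worse, because it creates many small pieces, each of which is satisfiable on its own.

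We obtain the following results.

- Balanced hypergraph partitioning, including bisection, is NP-hard to approximate within $2^{(\log\log n)^C}$ for every $C$, and hence within every polylogarithmic factor. This holds for hyperDAGs of maximum degree 2.
- The same is true for Minimum $p$-Union, also known as Small Set Bipartite Vertex Expansion.
- For both problems the factor rises to $2^{(\log n)^{1/40}}$ unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O((\log\log n)^2)})$.

We do not reach a polynomial factor, and we obtain no new bound for ordinary graphs.

## 2 Related work

Räcke [16] gave an $O(\log n)$-approximation for graph bisection. For hypergraph bisection, Räcke, Schwartz and Stotz [17] gave an $\widetilde O(\sqrt n)$-approximation, together with lower bounds under ETH and under the Dense vs. Random Conjecture. The work [14] extended the ETH bound to all $k$ and $\epsilon$ and to hyperDAGs of degree 2. Allowing nodes to be replicated gives a different problem, which has no finite approximation ratio [15].

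The bounds of [14, 17] go through Minimum $p$-Union or its graph case. With $M$ sets, this problem has an $M^{1/4+\gamma}$-approximation for every $\gamma>0$ [4]. Its ETH-hardness comes from Manurangsi's theorem on Densest $k$-Subgraph [11]. A revised version of that theorem assumes that 3-SAT needs time $2^{n^{1-o(1)}}$ (see [12]). Khot [9] excluded approximation schemes for bisection and Densest $k$-Subgraph, assuming that NP has no randomized subexponential algorithms.

The closest results under P ≠ NP concern constant factors. A preprint of OpenAI [13] proves that Uniform Sparsest Cut is hard within every constant. Bonnet [3] extracts a gap for balanced cuts from it, and Rashkovits [18] derives hardness of Densest $k$-Subgraph within some constant. We use none of these results.

Several ingredients of our proof are borrowed. Lemma B.1 adapts the argument of Kalev and Ta-Shma [7] for lossless expanders from multiplicity codes, which builds on [6]. Proof composition is from [1], and a constant number of algebraic composition rounds appears in [5]. Appendix C.3 encodes the sum-check protocol [10]. Our two commitments resemble incremental hashing [2] and polynomial commitments [8], but need no cryptographic assumption. Appendix A is a variant of the reduction and grid gadget of [14].

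## 3 Preliminaries

### 3.1 Hypergraphs and partitioning

We write $[m]=\{1,\dots,m\}$, and logarithms are binary. Fix $k\ge2$ and $0\le\epsilon<k-1$. A partition of the $n$ nodes of a hypergraph into $k$ parts is *$\epsilon$-balanced* if every part has at most $(1+\epsilon)\frac nk$ nodes. A hyperedge meeting $\lambda\ge2$ parts is *cut*. It costs $1$ in the cut-net metric and $\lambda-1$ in the connectivity metric. Our results hold for both.

**Definition 3.1.** The *partitioning problem* asks for an $\epsilon$-balanced partition of minimum cost. *Bisection* is the case $k=2$, $\epsilon=0$.

A *hyperDAG* [14] is obtained from a directed acyclic graph by forming, for each non-sink node, a hyperedge consisting of that node and its immediate successors.

### 3.2 Minimum $p$-Union

**Definition 3.2.** In *Minimum $p$-Union* (M$p$U), we are given a list of finite sets and an integer $p$. We must select $p$ members of the list whose union is as small as possible.

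## 4 Inapproximability result

**Theorem 4.1.** *Fix $k\ge2$ and $0\le\epsilon<k-1$, and consider the partitioning problem on hyperDAGs of maximum degree 2.*

1. *For every constant $C$, it is NP-hard to approximate within $2^{(\log\log n)^C}$.*
2. *It has no polynomial-time $2^{(\log n)^{1/40}}$-approximation unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O((\log\log n)^2)})$.*

**Theorem 4.2.** *Both statements hold for M$p$U, with $n$ denoting the instance size.*

The two theorems are connected by the following lemma, proved in Appendix A.

**Lemma 4.3.** *An M$p$U instance can be transformed in polynomial time into a hyperDAG of maximum degree 2 with the same optimum.*

*Proof of the theorems (sketch).* The sets of our M$p$U instance are records, each consisting of a question and a legal label. The elements of a set are partial views of the record. A small union therefore means that many selected records share each view.

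We start with one question, whose legal labels are the satisfying assignments. We then repeatedly replace a label by a shorter commitment to it, together with an opening that verifies its legality. Once labels have logarithmic length, all records can be listed.

Many labels have the same commitment. However, a solution contains only $p$ records, and within any family that small, most seeds make the commitment injective. We change the seed a few coordinates at a time, in such a way that a solution with a small union is forced to use many seeds.

We also show that openings are essentially unique. Hence a solution cannot inflate its count by opening one label in many ways, and its density transfers to the previous round. The full proof occupies Section 5 and Appendices B and C. ∎

## 5 Systems and composition

### 5.1 Systems

Let $\mathbb F=\mathbb F_q$ be a prime field. A *diagonal form* is a function $E(x)=\sum_a(\lambda_ax_a+\lambda'_ax_a^2)$, and a *diagonal equation* is $E(x)=\nu$ with $\nu\in\mathbb F$.

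**Definition 5.1.** A *system* of label length $W$ consists of the following.

- A finite set $\Omega$ of questions.
- For each $\omega\in\Omega$, a list of diagonal equations on $\mathbb F^W$. A *record* is a pair $(\omega,x)$ such that $x$ satisfies them; we then call $x$ *legal*.
- Views $\pi_1,\dots,\pi_J$ of the form $\pi_j(\omega,x)=(\phi_j(\omega),L_{j,\omega}x)$. Here $L_{j,\omega}:\mathbb F^W\to\mathbb F^W$ is linear, and all nonempty fibers of the map $\phi_j$ have the same size $D_j$.

The system is *satisfiable* if there are legal labels $(x_\omega)_{\omega\in\Omega}$ such that, for each $j$, the vector $L_{j,\omega}x_\omega$ depends only on $\phi_j(\omega)$.

By linear algebra, we may assume that each list has at most $2W+1$ equations.

We reduce from positive 1-in-3-SAT [19] with $W_0$ variables. The initial system has one question and no views. Its equations are $x_a^2=x_a$ for each variable and $x_a+x_{a'}+x_{a''}=1$ for each clause. Throughout, $W_0$ is sufficiently large, and asymptotic notation refers to $W_0\to\infty$. Set
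$$\mu=4\lceil(\log W_0)^{1/6}\rceil^2,\qquad \delta=\lceil W_0^{3/\mu}\rceil,\qquad q\text{ a prime in }[\delta^{30},2\delta^{30}].$$
We will choose an integer $c$ with $\log\mu\le c\le\mu^{1/13}$, and a bound $t\le(\log\mu)^2$ on the number of rounds. Put
$$\Lambda=q^{4t\mu},\qquad s=130t\mu .$$
Then $\log\delta=\Theta(\mu^2)$, so $2^\mu$ and $s$ are $\delta^{o(1)}$. Also $q^\mu=W_0^{O(1)}$ and $\delta^s>\delta^9\Lambda$.

**Definition 5.2.** A *$g$-cluster* is a nonempty set $S$ of at most $\Lambda$ records such that $|\pi_j(S)|\le g|S|/D_j$ for every $j$.

### 5.2 Shortening the labels

Write $\eta(W)=\max(1,\lceil\log_\delta W\rceil)$. The next lemma is proved in Appendix C.

**Lemma 5.3 (composition).** *Let $\mathcal S$ be a system with $J\le4t$ views and label length $W\le W_0$. One can construct a system $\mathcal S'$ with $J+4$ views and at most $q^{4\mu}$ times as many questions, such that:*

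- *if $\mathcal S$ is satisfiable, then so is $\mathcal S'$;*
- *if $\mathcal S'$ has a $g$-cluster with $1\le g\le2^{c/4}$, then $\mathcal S$ has a $16tg$-cluster.*

*The new label length $W'$ can be made to satisfy either of the following.*

*(a) For positive integers $\rho,d,T$ with $\rho T\le\mu/2$, $d\le\delta$ and $W\le\binom{\rho+d}{d}^T\le\delta^{\mu/2}$,*
$$W'\le Js^{\eta(W)}+(d\mu)^{O(1)}\binom{\rho+3d}{\rho}\binom{c+3dT}{c}.$$

*(b) If $W\le\delta$, then $W'=O(ts+cW/\sqrt\mu)$.*

*The construction takes time polynomial in $|\Omega|$, $W_0$ and $W'$.*

### 5.3 Proof of Theorems 4.1 and 4.2

For part 1, assume that $C$ is a positive integer and take $c=\lceil(\log\mu)^{C+1}\rceil$. For part 2, take $c=\lfloor\mu^{1/13}\rfloor$. We apply Lemma 5.3 in three phases.

*Phase 1.* Apply (a) three times, with $\rho=1$, $T=\mu/2$ and $d=\lceil W^{2/\mu}\rceil$. The second term of the bound has logarithm $O(c\log\mu+\frac c\mu\log W)$. The first term is zero in round one, and $\eta(W)=O(c)$ afterwards. Thus $\log W$ goes from $O(\mu^3)$ to $O(c\mu^2)$, then $O(c^2\mu)$, then $O(c^3)$. From now on $\eta(W)=1$.

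*Phase 2.* Apply (a) with $d=1$, $\rho=\sqrt\mu$ and $T=\lceil2\log W/\log\mu\rceil$. This is allowed because $T=O(c^3)=o(\sqrt\mu)$. We get $W'\le\mu^{O(1)}(c+1)^{3T}$, so
$$\log W'\le O(\log\mu)+\theta\log W,\qquad\theta=\frac{6\log(c+1)}{\log\mu}\le\frac12 .$$
In part 1 we have $\theta=(\log\mu)^{-1+o(1)}$, so $3C+4$ rounds give $W=\mu^{O(1)}$. In part 2, $O(\log\mu)$ rounds do.

*Phase 3.* A constant number of applications of (b) give $W=O(ts)=O(t^2\mu)$.

These bounds on the number of rounds do not depend on $t$. We can therefore fix $t=O(1)$ in part 1 and $t=O(\log\mu)$ in part 2. The final system has $p:=|\Omega|\le\Lambda$ questions. Its records can be listed in time $W_0^{O(t^2)}$.

Create $D_j$ elements for every image of every view $\pi_j$, and let the set of a record consist of the elements of its images. A family $S$ of records then has a union of size $\sum_jD_j|\pi_j(S)|$.

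If the formula is satisfiable, so is the final system. This gives $p$ records with a union of size at most $4tp$.

If the formula is unsatisfiable, the initial system has no records. Hence the final system has no $g$-cluster for $g=2^{c/4}/(16t)^t$, and any $p$ records have a union larger than $gp$. (If there are fewer than $p$ records, output any instance with optimum above $gp$.)

The gap is $g/4t\ge2^{c/5}$. Both the M$p$U instance and the hyperDAG of Lemma 4.3 have size $n\le W_0^{O(t^2)}$. In part 1, $c=\Theta((\log\log W_0)^{C+1})$. In part 2, $c=\Theta((\log W_0)^{1/39})$. In both cases the gap exceeds the stated factor. ∎

## A From Minimum $p$-Union to partitioning

*Proof of Lemma 4.3.* Let the instance have $M$ sets with union $[U]$. Put $\tau=U^2+5U$ and $b=(M+1)\tau+(U+4)^2$.

**Blocks.** A block with $b'\ge b$ nodes contains an $\ell\times\ell$ grid, where $\ell=\lfloor\sqrt{b'}\rfloor-1\ge U+3$. The other nodes are spread evenly over the rows, so each row gets between 2 and 5 extra nodes. Each column is a hyperedge, and so is each row together with its extra nodes. The first extra node of row $i$ is *port $i$*.

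**Construction.** Choose a multiple $n=O(Mb)$ of $k$ such that the capacity $n_0=\lfloor(1+\epsilon)n/k\rfloor$ satisfies $(M+1)b\le n_0\le n-Mb$. Create a block of size $b$ for each set, and an *anchor* block of size $n_0-(M-p)b$. Add isolated nodes to reach $n$ nodes. For each $i\in[U]$, add a *main hyperedge* containing port $i$ of the anchor and port $i$ of the block of every set containing $i$.

All degrees are at most 2. Let each row be generated by its second extra node, each column by its node in row 1, and each main hyperedge by its anchor port. Arcs lead from second extra nodes to other nodes, or from the remaining generators to sinks. So this is a hyperDAG.

**From sets to partitions.** Given $p$ sets, put their blocks in part 2 and all other blocks in part 1. Distribute the isolated nodes within the capacities. Exactly the main hyperedges of the union are cut, each at cost 1.

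**From partitions to sets.** Since any $p$ sets have a union of size at most $U$, consider a balanced partition of cost at most $U$. Every block has an uncut row and an uncut column. Hence all its uncut rows and columns lie in one part, its *home*, and at most $\tau$ of its nodes lie elsewhere.

If more than $M-p$ set blocks shared the anchor's home, that part would have at least $n_0+b-(M+1)\tau>n_0$ nodes. So at least $p$ set blocks have another home. For every element $i$ of such a set, either main hyperedge $i$ or row $i$ of some block is cut. These hyperedges are distinct for distinct $i$, so the cost is at least the size of the union. ∎

## B Decoding within small families

### B.1 Jets and fingerprints

Let $K\supseteq\mathbb F$ be a field and let $1\le N\le\delta^2$. For $f\in K[v,z]$ and $a\in\mathbb F$, put
$$\mathrm{jet}_af=\big((\partial_z^lf)(v,a)\big)_{0\le l<s}.$$
Adding a multiple of $(z-a)^s$ to $f$ does not change this jet.

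**Lemma B.1.** *Let $\mathcal Y\subseteq K[v,z]$ consist of at most $\delta\Lambda$ polynomials of degree at most $N$. For each $f\in\mathcal Y$, one can declare at most $\delta^4$ elements of $\mathbb F$ bad, and the rest good, so that the following hold.*

*(i) The map $\mathrm{jet}_a$ is injective on the members of $\mathcal Y$ for which $a$ is good.*

*(ii) Let $a\in\mathbb F$, and let $\mathcal J\in K[v,\xi]^s$ have degree at most $N$. There are $H_1\in K[v,z,\xi]$ and $0\ne H_2\in K[v,\xi]$ of degree at most $\delta^7$ with this property. If $a$ is good for $f\in\mathcal Y$, and $X\in K[v]$ satisfies $\mathrm{jet}_af=\mathcal J(v,X)$ and $H_2(v,X)\neq0$, then $f=H_1(v,z,X)/H_2(v,X)$.*

*Proof.* For $Q\in K[Z_0,\dots,Z_{s-1}]$, write $Q[f]=Q(f,\partial_zf,\dots,\partial_z^{s-1}f)$. Consider polynomials $Q$ with individual degrees below $\delta$. Then $Q[f]$ has degree below $\delta^4$. Requiring $Q[f]=0$ for all $f\in\mathcal Y$ imposes at most $\delta^9\Lambda<\delta^s$ linear conditions, so there is a nonzero solution $Q_0$.

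Obtain $Q_{h+1}$ by differentiating $Q_h$ in its highest-indexed variable, until a constant is reached. All $Q_h$ are nonzero, since $\delta<q$. Let $h(f)\ge1$ be the least $h$ with $Q_h[f]\ne0$. Declare $a$ bad for $f$ if $Q_{h(f)}[f](v,a)=0$. For good $a$, the index $h(f)$ is the least $h$ with $Q_h(\mathrm{jet}_af)\ne0$, so the jet determines it.

Fix $h=h(f)$, and let $Z_j$ be the highest variable of $Q_{h-1}$. Differentiating $Q_{h-1}[f]=0$ gives
$$Q_h[f]\,\partial_z^{j+1}f=-\sum_{l<j}\frac{\partial Q_{h-1}}{\partial Z_l}[f]\;\partial_z^{l+1}f .$$
Differentiate $f$ repeatedly, each time eliminating $\partial_z^{j+1}f$ with this identity. By induction, $\partial_z^lf=Q_{h,l}[f]/Q_h[f]^{2l}$, where $Q_{h,l}\in K[Z_0,\dots,Z_j]$ has degree at most $1+2ls\delta$ and depends only on $h$ and $l$. As $N<q$, Taylor's formula gives, for good $a$,
$$f=\sum_{l\le N}\frac{Q_{h,l}(\mathrm{jet}_af)}{Q_h(\mathrm{jet}_af)^{2l}}\cdot\frac{(z-a)^l}{l!}.$$
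This proves (i).

For (ii), take the least $h$ with $Q_h(\mathcal J)\ne0$, and put $H_2=Q_h(\mathcal J)^{2N}$. Every $f$ as in the statement has $h(f)=h$. In particular there is no such $f$ if $h=0$. Otherwise, substituting $\mathcal J$ in the last formula and clearing denominators gives $H_1$. The degrees are $O(s\delta N^2)$, which is at most $\delta^7$. ∎

**Corollary B.2.** *For $W\le W_0$, there are explicit linear maps $\mathrm{fp}_\sigma:\mathbb F^W\to\mathbb F^{s^{\eta(W)}}$, indexed by $\sigma\in\mathbb F^\mu$, with this property. Given at most $\Lambda$ vectors, one can declare at most a $\mu\delta^4/q$ fraction of the seeds bad for each vector, so that $\mathrm{fp}_\sigma$ is injective on the vectors for which $\sigma$ is good.*

*Proof.* Read a vector as the coefficients of a polynomial in $\eta(W)\le\mu$ variables with individual degrees below $\delta$. For $i=1,\dots,\eta(W)$, take the jet in the $i$-th variable at $\sigma_i$.

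Fix $\sigma_1,\dots,\sigma_{i-1}$. Before step $i$ we have at most $\Lambda$ polynomials in the $i$-th variable, with coefficients in a finite-dimensional $\mathbb F$-space. Embed that space linearly in the rational function field $K=\mathbb F(\zeta)$ and apply Lemma B.1(i). A union bound over $i$ finishes the proof. ∎

### B.2 Substituting letters

Let $m\le\mu$, and call the elements of $[m]$ *axes*. For an axis $i$ and $a\in\mathbb F$, define the *letter*
$$X_i(a)=a\,(z_1+iz_2-a)^s .$$
Give $z_1,z_2$ weight 1, and give further variables $\xi_1,\dots,\xi_m$ weight $s$. For $B\subseteq[m]$, let $\mathcal V(B)$ be the set of tuples, of some fixed length, of polynomials in $\mathbb F[z_1,z_2,(\xi_i)_{i\in B}]$ of weighted degree at most $N$. For $\Phi\in\mathcal V(B)$ and $u\in\mathbb F^B$, let $\Phi(u)$ be the result of substituting $\xi_i=X_i(u_i)$.

In proofs we identify a tuple $(\Phi_l)_l$ with the single polynomial $\sum_l\zeta^l\Phi_l$, where $\zeta$ is a new variable of weight 0.

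**Lemma B.3.** *Given at most $\Lambda$ triples $(B,\Phi,u)$ as above, one can call some of them regular so that:*

- *a regular triple is determined, among regular triples, by $B$, $u$ and $\Phi(u)$;*
- *in an irregular triple, some $u_i$ lies in a set of at most $\delta^7$ values that depends only on $i$, $B$, $\Phi$ and the other coordinates of $u$.*

*Proof.* First consider substituting only $\xi_i$ in a family of at most $\Lambda$ polynomials $\Phi=\sum_ef_e\xi_i^e$. Use coordinates $z=z_1+iz_2$ and $v=z_2$, and put the remaining variables into $K$. For each $e$, apply Lemma B.1 to the family of coefficients $f_e$. Call $a$ bad for $\Phi$ if $a=0$ or $a$ is bad for some $f_e$. There are at most $\delta^7$ such values.

For good $a$, the jet of $\sum_ef_eX_i(a)^e$ at $a$ equals $\mathrm{jet}_af_0$, and so determines $f_0$. Subtract $f_0$, divide by $X_i(a)$, and repeat. This recovers $\Phi$.

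Now, for each $B$, substitute its axes in increasing order, applying this argument to the family of partial substitutions at each step. Call a triple regular if every step is good. ∎

### B.3 Gluing lines

The next lemma plays the role of a low-degree test. It allows many points to have the same coordinates.

**Lemma B.4.** *Let $A\subseteq[m]$. Consider at most $\Lambda$ points $\tau$, each with coordinates $u(\tau)\in\mathbb F^A$ and a value $f_\tau\in\mathcal V(\emptyset)$. Suppose that, for each $i\in A$, the points are partitioned into $i$-lines such that on each $i$-line:*

- *$u_i$ is injective and the other coordinates are constant;*
- *$f_\tau=P(u_i(\tau))$ for a single $P\in\mathcal V(\{i\})$.*

*Let $L$ be the total number of lines. After deleting at most $\delta^{17}L$ points, we can assign $\Phi_\tau\in\mathcal V(A)$ to the remaining points so that $f_\tau=\Phi_\tau(u(\tau))$ and $\Phi_\tau$ is constant on every line.*

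*Proof.* We grow a set $B\subseteq A$ from $\emptyset$. We maintain $\Phi_\tau\in\mathcal V(B)$ with $f_\tau=\Phi_\tau(u_B(\tau))$, such that:

- for $j\in B$, $\Phi_\tau$ is constant on each $j$-line;
- for $j\in A\setminus B$, each $j$-line has a polynomial $P\in\mathcal V(B\cup\{j\})$ that gives $\Phi_\tau$ when we substitute $\xi_j=X_j(u_j(\tau))$.

To add an axis $i$, let $\Phi'_\tau=\sum_ef_{e,\tau}\xi_i^e$ be the polynomial of the $i$-line through $\tau$. It is constant on $i$-lines and evaluates to $f_\tau$. We must restore the invariant for each $j\ne i$.

Use coordinates $z=z_1+iz_2$ and $v=z_1+jz_2$, and let $K=\mathbb F(\zeta,(\xi_l)_{l\in B})$. Then $X_j(b)=b(v-b)^s$ does not involve $z$. Apply Lemma B.1 to each family $\{f_{e,\tau}\}_\tau$. Delete the points whose $u_i$ is zero or bad for some $f_{e,\tau}$. This removes at most $\delta^7$ points per $i$-line.

Fix a $j$-line, and let $a$ be the common value of $u_i$ on it. If $j\in B$, the decoding in Lemma B.3 shows that $\Phi'_\tau$ is constant on the line. For $j\notin B$ we need a claim. In it, "polynomial" means polynomial over $\mathbb F$ in all variables involved, and $\xi=\xi_j$.

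**Claim.** *Let $R=H_1/H_2$, where $H_1,H_2\in K[v,z,\xi]$ have degree at most $\delta^7$. Suppose that for at least $\delta^{15}$ values $b\in\mathbb F$, the denominator is nonzero at $\xi=X_j(b)$, and $R(X_j(b))$ is a polynomial of weighted degree at most $N'$. Then $R$ is a polynomial of weighted degree at most $N'$.*

To prove it, make $H_1$ and $H_2$ coprime in $K(z)[v,\xi]$. Suppose that $H_2$ involves $\xi$, and let $H_2^{\rm top}$ be its part of highest weight in $v,\xi$. Then $H_2(v,X_j(b))$ has positive degree in $v$ whenever $H_2^{\rm top}(1,b)\neq0$, which excludes at most $\delta^7$ values $b$.

For each other given $b$, this polynomial divides $H_1(v,X_j(b))$. So a root $v_b$ of it, in the algebraic closure of $K(z)$, gives a common zero $(v_b,\,b(v_b-b)^s)$ of $H_1$ and $H_2$. By Bézout's theorem there are at most $\delta^{14}$ common zeros, and each arises from at most $s+1$ values $b$. Since $\delta^7+(s+1)\delta^{14}<\delta^{15}$, this is a contradiction.

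Hence $R=\sum_{l\le\delta^7}r_l\xi^l$ with $r_l\in K(v,z)$. Regard $R(X_j(b))$ as a polynomial in a formal variable $b$. Its degree is at most $(s+1)\delta^7$. By interpolation, its coefficients are $\mathbb F$-linear combinations of the given values, so they are polynomials of weighted degree at most $N'$.

The leading coefficient of $X_j(b)$ in $b$ is $\pm1$. Descending induction on $l$ therefore shows that every $r_l$ is a polynomial. Finally, the highest-weight part of $R$ stays nonzero under $\xi\mapsto bv^s$. So $R$ has the same weighted degree as $R(X_j(b))$, which proves the claim.

We return to the $j$-line, and write $b=u_j(\tau)$. If the line ever has fewer than $\delta^{15}$ points, delete all of them. Starting with $P_0=P$, we construct polynomials $P_e$ of weighted degree at most $N-se$ such that, on the line,
$$P_e(X_j(b))=\sum_{e'\ge e}f_{e',\tau}\,X_i(a)^{e'-e}.$$

Given $P_e$, let $\mathcal J=\mathrm{jet}_aP_e$, with $\xi$ treated as a constant. Since $X_j(b)$ does not involve $z$, we have $\mathrm{jet}_af_{e,\tau}=\mathcal J(v,X_j(b))$. Apply Lemma B.1(ii) and delete the at most $\delta^7$ points where the denominator vanishes. The claim then gives a polynomial $R_e$ of weighted degree at most $N-se$ with $f_{e,\tau}=R_e(X_j(b))$ on the line. A second application of the claim shows that $P_{e+1}=(P_e-R_e)/X_i(a)$ is as required.

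The polynomial $\sum_eR_e\xi_i^e$ restores the invariant on this line. Adding one axis deletes at most $\delta^{16}L$ points, and there are at most $\mu$ axes. ∎

## C Proof of the composition lemma

### C.1 The common part

Each variant of Lemma 5.3 uses a number $m\le\mu$ of axes and a commitment $\mathrm{com}(x,u)$ with seed $u\in\mathbb F^m$. If a variant needs a particular label length, we pad $x$ with coordinates that the equations force to be zero. The padded length is at most $\delta^{\mu/2}$.

Given $\omega\in\Omega$, $\sigma\in\mathbb F^\mu$ and claimed fingerprints $o=(o_1,\dots,o_J)$, consider these conditions on $x$:
$$x\text{ is legal for }\omega,\qquad\mathrm{fp}_\sigma(L_{j,\omega}x)=o_j\quad(j\in[J]).\tag{1}$$
They form at most $\delta^\mu$ diagonal equations. Multiply them by distinct monomials in $\alpha\in\mathbb F^\mu$ with individual degrees below $\delta$, and add. We obtain one equation
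$$E(x)=\nu(o),\tag{2}$$
where the diagonal form $E$ and the affine function $\nu$ depend on $(\omega,\sigma,\alpha)$. If $x$ violates (1), then by the Schwartz–Zippel lemma it satisfies (2) for at most a $\mu\delta/q$ fraction of the $\alpha$.

**The new system.** A question is a tuple $(\omega,\sigma,\alpha,u,I)$, where $I\subseteq[m]$ has size $c$. A label consists of $o$, a commitment value $y$, and an opening. Each variant defines legality and two linear functions of the label, the *hull part* and the *point part*. The point part includes $y$. The views are as follows.

| View | Effect on the question | Label data kept |
|---|---|---|
| hull | forgets $u_I$ | $o$ and the hull part |
| point | forgets $I$ | $o$ and the point part |
| output | forgets $I,\alpha$ | $o$ and $y$ |
| commitment | forgets $I,\alpha,\sigma$ | $y$ |
| inherited, $j\in[J]$ | keeps only $\phi_j(\omega),\sigma$ | $o_j$ |

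We call images of the first two views *hulls* and *points*. We will verify two properties for each variant.

**(H)** Every $x$ satisfying (2) has a legal honest label with $y=\mathrm{com}(x,u)$. Its hull part does not depend on $u_I$, and its point part does not depend on $I$.

**(D)** Let $S$ be a $g$-cluster with $g\le2^{c/4}$. After deleting $o(|S|)$ records, we can assign a vector $x$ to each remaining record so that:

1. $x$ satisfies (2);
2. a remaining record is determined by its question, $o$ and $x$;
3. at most $2^m$ vectors are assigned to records with the same $(u,y)$.

**Completeness.** Given satisfying labels $x_\omega$, use their true fingerprints and honest labels. By (H), these satisfy the new system.

**Soundness.** We repeatedly use the following consequence of Definition 5.2. If we delete at most $\beta D_j$ records above each image of a view $\pi_j$, then we delete at most $\beta g|S|$ records in total.

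Apply (D), and delete the records whose $x$ violates (1). Above an output image there are at most $2^m$ vectors $x$, and a record is determined by $(x,\alpha,I)$. So at most $g2^m\mu\delta|S|/q=o(|S|)$ records are lost.

Now $(\omega,x)$ is an old record, and $(\omega,\sigma,x)$ determines $o$. For each $j$, apply Corollary B.2 to the vectors $L_{j,\omega}x$ that occur. Delete the records whose $\sigma$ is bad for one of their $J$ vectors. Above a commitment image there are at most $2^m$ vectors $x$, and a record is determined by $(x,\sigma,\alpha,I)$. So at most $g2^mJ\mu\delta^4|S|/q=o(|S|)$ records are lost. Among the survivors, the $j$-th inherited image determines the old image $\pi_j(\omega,x)$.

Let $\Gamma$ be the number of triples $(\alpha,u,I)$. The $j$-th inherited view has fiber size $D_j\Gamma$. While some image of such a view carries a positive number of records below $D_j\Gamma/(16tg)$, delete them. This removes at most $J|S|/(16t)\le|S|/4$ records, so some remain.

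Let $\bar S$ be the set of old records $(\omega,x)$ that still occur. For fixed $\sigma$, each accounts for at most $\Gamma$ remaining records. So every image in $\pi_j(\bar S)$ has at least $D_j/(16tg)$ preimages in $\bar S$. As $|\bar S|\le|S|\le\Lambda$, the set $\bar S$ is a $16tg$-cluster.

It remains to construct the two variants.

### C.2 Variant (b): a linear commitment

Put $\kappa=\sqrt\mu$, $m=4\kappa$ and $b=\lceil W/\kappa\rceil$. Split $x$ into chunks $x^{(1)},\dots,x^{(\kappa)}\in\mathbb F^b$, and write $E(x)=\sum_lE_l(x^{(l)})$. Let $w(\cdot)$ be the vector-valued polynomial of degree below $\kappa$ with $w(l)=x^{(l)}$. Identify $\mathbb F^b$ with the polynomials in $z$ of degree below $b$, and define
$$\mathrm{com}(x,u)=\sum_{i\in[m]}w(i)\,(z-u_i)^s .$$

A label contains $y\in\mathbb F[z]$ of degree below $s+b$. Its opening consists of vectors $w_i\in\mathbb F^b$ for $i\in I$, a univariate polynomial $P_0$ of degree below $\kappa$, and univariate polynomials $P_1,\dots,P_\kappa$ of degree below $2\kappa$. The label is legal if
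$$\sum_{l\in[\kappa]}P_l(l)=\nu(o),\qquad y(\alpha_1)=\sum_{i\in[m]}P_0(i)(\alpha_1-u_i)^s,$$
$$P_0(i)=w_i(\alpha_1),\qquad P_l(i)=E_l(w_i)\qquad(i\in I,\ l\in[\kappa]).$$
These are diagonal equations. The label length is $O(Js+s+cb+\kappa^2)$, as required.

The point part is $(y,P_0,\dots,P_\kappa)$. The hull part consists of the opening and $y-\sum_{i\in I}w_i(z-u_i)^s$. Property (H) holds with $w_i=w(i)$, $P_0=w(\cdot)|_{z=\alpha_1}$ and $P_l=E_l(w(\cdot))$.

*Proof of (D).* **The commitment determines the opened vectors.** Apply Lemma B.1 to all polynomials $y-w_i(z-u_i)^s$ arising from a record of $S$ and an axis $i\in I$. Delete a record if some $u_i$ is bad for the corresponding polynomial.

A record is determined by its hull and $u_I$. For a fixed hull, the $i$-th polynomial does not depend on $u_i$. Thus at most $c\delta^4q^{c-1}$ records are deleted per hull, and $o(|S|)$ in total.

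In the remaining records, $\mathrm{jet}_{u_i}y$ determines the $i$-th polynomial. Hence $(u_i,y)$ determines $w_i$; call this value $\hat w_i$. In particular, a record is determined by its point and $I$.

**Most axes are opened.** For a point, let $A$ be the union of the sets $I$ of its remaining records. Delete all records of points with $|A|\le3m/4$. Each such point has at most $(3/4)^c\binom mc$ records. The loss is at most $g(3/4)^c|S|=o(|S|)$.

At a remaining point, the values $P_l(i)$ for $i\in A$ are determined by $(\omega,\sigma,\alpha,u,y)$. Any two sets $A$ share more than $2\kappa$ axes. So a remaining record is determined by its output image, $\alpha$ and $I$.

**The commitment is honest.** Group the records by their output image and their set $A$. Delete each group in which $\alpha_1$ takes at most $s+b$ values. The loss is at most $g2^m(s+b)|S|/q=o(|S|)$.

In a surviving group, interpolate $w(\cdot)$ through the values $\hat w_i$ at the first $\kappa$ axes of $A$, and let $x$ be the corresponding vector. For each record of the group, $P_0=w(\cdot)|_{z=\alpha_1}$. Therefore the identities
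$$w(i)=\hat w_i\quad(i\in A),\qquad y=\mathrm{com}(x,u)$$
hold at more than $s+b$ values of $z$, and so hold identically. Also $P_l=E_l(w(\cdot))$ for $l\in[\kappa]$, since both sides agree on $A$.

Thus every record of the group is honest for $x$, which gives (D1) and (D2). The vector $x$ depends only on $(u,y,A)$, which gives (D3). ∎

### C.3 Variant (a): a polynomial commitment

Put $m=\mu$, $r=\rho T$ and $N=3dTs\le\delta^2$. Divide variables $Y_1,\dots,Y_r$ into groups $Y_{(1)},\dots,Y_{(T)}$ of size $\rho$. The set $\mathcal H=\{e\in\mathbb N^\rho:|e|\le d\}$ is an interpolation set for polynomials of degree at most $d$.

Index the padded vector $x$ by $\mathcal H^T$. Let $G_x$ be its unique interpolant of degree at most $d$ in each group. Define
$$Y_l(u)=\sum_{i\in[m]}i^{\,l}X_i(u_i),\qquad\mathrm{com}(x,u)=G_x(Y(u))\in\mathbb F[z_1,z_2].$$
Any $r$ columns of the matrix $(i^{\,l})_{l\in[r],\,i\in[m]}$ are linearly independent.

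**The honest tuple.** Let $\lambda,\lambda'$ be the coefficient vectors of $E$. Put $G=G_x$ and $P_T=G_\lambda G+G_{\lambda'}G^2$. Obtain $P_{h-1}$ by summing $P_h$ over $Y_{(h)}\in\mathcal H$, so that $P_0=E(x)$.

Let $G_{h,e}$ and $P_{h,e}$ be the coefficients of the monomial $Y_{(h)}^e$ in $G$ and in $P_h$. They do not involve group $h$. If (2) holds, then for all $h\in[T]$,
$$\begin{gathered}G=\sum_{|e|\le d}Y_{(h)}^eG_{h,e},\qquad P_h=\sum_{|e|\le3d}Y_{(h)}^eP_{h,e},\qquad P_{h-1}=\sum_{|e|\le3d}\Big(\sum_{a\in\mathcal H}a^e\Big)P_{h,e},\\ P_T=G_\lambda G+G_{\lambda'}G^2,\qquad P_0=\nu(o).\end{gathered}\tag{3}$$

The honest tuple lists all $G_{h,e}$ and $P_{h,e}$. For each such entry $V$, it also lists $V^{[l]}=\partial V/\partial Y_l$ for every $Y_l$ outside group $h$. We put $V^{[l]}=0$ for $Y_l$ inside group $h$. After substituting $Y=Y(u)$, the chain rule gives
$$\partial V=\sum_{l\in[r]}V^{[l]}\,\partial Y_l(u)\qquad\text{for }\partial\in\{\partial/\partial z_1,\ \partial/\partial z_2\}.\tag{4}$$

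**Labels.** An opening is a tuple $\Psi\in\mathcal V(I)$ indexed like the honest tuple. The hull part is $\Psi$, and the point part is $(y,\Psi(u_I))$. The label is legal if the entries of $\Psi(u_I)$ satisfy (3) and (4) with $Y=Y(u)$ and $G=y$. Here $P_1,\dots,P_T$ abbreviate the sums in the second equation of (3).

We store $y$, which has degree at most $N$, by its values on the grid $\{0,\dots,3N\}^2$. The only nonlinear identity has degree at most $3N$, so it amounts to diagonal equations on this grid. Counting the coefficients of $\Psi$ gives the length bound (a).

For (H), take the honest tuple and substitute $Y_l=\sum_{i\in I}i^{\,l}\xi_i+\sum_{i\notin I}i^{\,l}X_i(u_i)$.

*Proof of (D).* **A point and $I$ determine the record.** Apply Lemma B.3 to the triples $(I,\Psi,u_I)$, and delete the irregular records. A record is determined by its hull and $u_I$. So we delete at most $c\delta^7q^{c-1}$ records per hull, and $o(|S|)$ in total. A remaining record is determined by its point and $I$. In particular, each point has at most $2^m$ records.

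**Choosing lines.** Delete the points whose sets $I$ cover fewer than $r$ axes. Since $r\le m/2$, this loses at most $g2^{-c}|S|=o(|S|)$ records.

For each other point, choose a set $A$ of $r$ covered axes. For each $i\in A$, choose one of its records with $i\in I$. The *$i$-trace* of the point consists of $(\omega,\sigma,\alpha,o)$, the coordinates of $u$ other than $u_i$, and that record's $\Psi$ with all variables $\xi_j$, $j\neq i$, replaced by their letters.

For each $A$, group the points that chose $A$ into $i$-lines by their $i$-traces. These lines satisfy the hypotheses of Lemma B.4, with values $\Psi(u_I)$. A hull gives at most $cq^{c-1}$ traces, so the number of lines over all $A$ is
$$L\le2^mgc\,|S|/q .$$
Deleting $O(\delta^{17}L)$ points therefore costs only $o(|S|)$ records.

**Gluing.** Apply Lemma B.4 for each $A$. Then repeatedly delete the points of any line with at most $\delta^3$ remaining points.

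Consider a connected component of what remains, where points on a common line are adjacent. On it, $(\omega,\sigma,\alpha,o)$, the coordinates of $u$ outside $A$, and the tuple $\Phi\in\mathcal V(A)$ are all constant.

A polynomial in $u_A$ with individual degrees at most $\delta^3$ that vanishes on the component is zero. Indeed, the lines of one direction show that all its coefficients in that variable vanish on the component, and we continue by induction.

Substitute $\Phi(u_A)$ into (3) and (4), with $G$ defined by the first sum for $h=1$. The resulting identities have individual degrees $O(N)$, which is below $\delta^3$. So they hold with $u_A$ treated as formal variables.

**The tuple is honest.** Keep the letters outside $A$ fixed. The change of variables between $(\xi_i)_{i\in A}$ and $Y$ is invertible over $\mathbb F[z_1,z_2]$. So we can write each entry of $\Phi$ as a polynomial $\widetilde V(z_1,z_2,Y)$ of degree below $q$. The letters $X_i(u_i)$, $i\in A$, are algebraically independent over $\mathbb F(z_1,z_2)$. Hence (3) holds in $\mathbb F[z_1,z_2,Y]$.

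For an entry $V=G_{h,e}$ or $V=P_{h,e}$, put $\Delta_l=\partial\widetilde V/\partial Y_l-\widetilde V^{[l]}$. By the chain rule, (4) says that at $Y=Y(u)$,
$$\partial\widetilde V+\sum_{i\in[m]}\Big(\sum_{l\in[r]}i^{\,l}\Delta_l\Big)\,\partial X_i(u_i)=0,\tag{5}$$
where $\partial\widetilde V$ is taken with $Y$ held fixed.

Take $\partial=\partial/\partial z_1$ and $i\in A$. In the variable $u_i$, the letter $X_i(u_i)$ has degree $s+1$, while $\partial X_i(u_i)$ has degree $s$. So the $i$-th summand of (5), if nonzero, has degree congruent to $s$ modulo $s+1$. The rest of (5) depends on $u_i$ only through $X_i(u_i)$, so it is zero or has degree divisible by $s+1$. The $i$-th summand must therefore vanish.

Thus $\sum_li^{\,l}\Delta_l=0$ for all $r$ axes $i\in A$, and so every $\Delta_l$ is zero. Equation (5) then shows that both $z$-derivatives of $\widetilde V$ vanish. Since degrees are below $q$, the polynomial $\widetilde V$ lies in $\mathbb F[Y]$, does not involve group $h$, and has the entries $\widetilde V^{[l]}$ as its derivatives.

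By the first identity in (3), $G$ has degree at most $d$ in each group. So $G=G_x$ for a unique $x$, and the $G_{h,e}$ are its coefficients. Descending induction on $h$ shows that the $P_{h,e}$ are honest too, and $P_0=\nu(o)$ is equation (2).

Assign $x$ to all records of the component. This gives (D1). The point of a record is determined by its question, $o$ and $x$, and the record is determined by its point and $I$. This gives (D2).

**Few vectors share a commitment.** For each remaining point, let $\Phi^x$ be $G_x$ written in the variables $\xi_i$, with the letters outside $A$ substituted. It is constant on lines, and $\Phi^x(u_A)=y$. Apply Lemma B.3 to the triples $(A,\Phi^x,u_A)$, and delete the irregular points. There are at most $\delta^7L$ of them.

Now $(A,u,y)$ determines $\Phi^x$, and hence $x$. There are at most $2^m$ sets $A$, which gives (D3). This completes the proof of Lemma 5.3. ∎
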